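\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\N}{\mathbb N}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\test}{\mathrm{test}}
\newcommand{\cell}{\mathrm{cell}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Lg}[1]{\mathbf L_{\mathrm{#1}}}
\newcommand{\TT}{\mathcal T}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{REM}[Theorem]{Remark}
\newtheorem{Problem}{Problem}
\newenvironment{Rem}{\begin{REM}\normalfont}{\end{REM}}
\newcommand{\PROOF}[1][]{\noindent\textsc{Proof#1:} }
\newcommand{\END}{\hfill$\square$\medskip}

\begin{document}

\title{The propositional logic of Kleene's realizability\\
  is undecidable and not axiomatisable}
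\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}%
\footnotetext{\textbf{MSC 2020:} 03B55, 03F50, 03D35, 03G30}}

\section{Introduction}

Kleene's realizability \cite{Kl} interprets the intuitionistic connectives
by algorithms. A realizer of a disjunction names one side and realizes it,
and a realizer of an implication is a program that turns realizers of the
premise into realizers of the conclusion. A propositional formula is called
realizable if all its arithmetical instances are. Every intuitionistic
tautology is realizable, and Rose \cite{Ro} discovered in 1953 that the
converse is false. Further examples were found by Tseitin, Jankov, Plisko
and others, and Varpakhovski\u{\i} proposed a calculus that accounts for
them; the history is told in Plisko's survey \cite{Pl2}. For formulae
without negation and $\bot$, realizability is just intuitionistic
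provability (see \cite{Pl2}), while for predicate formulae it is not even
arithmetical \cite{Pl1}. For the full propositional language, the two basic
questions have, to our knowledge, remained open: is the set of realizable
formulae decidable, and is it at least recursively axiomatisable?

We answer both questions in the negative. The set of realizable
propositional formulae is $\Pi^0_2$-hard, so neither it nor its complement
is recursively enumerable. This holds for each of the usual variants of the
notion, including the propositional logic of the effective topos.

Our approach has parallels with the analysis by Darni\`ere and Junker \cite{DJ} of
Bellissima's construction \cite{Be} of the free Heyting algebras. There,
the points of a Kripke model are described by formulae, their labels are
recovered from common successors of pairs of points, and the algebra is
studied inside a profinite completion. Here we study a realizer.
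Formulae resembling Bellissima's describe two families of points, common
successors are labelled by tiles, and a grid is reconstructed in a
profinite space attached to the realizer. No theorem of \cite{DJ} is needed
for this. The main obstacle is that realizers are partial functions, whose
domains an algorithm cannot recognise.

The sections are arranged in the following way. Section~\ref{S-basic}
recalls the variants of realizability and two classical examples.
Section~\ref{S-constr} associates a formula with every domino system and
states the main theorem. In Section~\ref{S-real} we construct a realizer of
this formula under one assumption on the tilings, and in
Section~\ref{S-refute} we refute an arithmetical instance of it under an
opposite assumption. Section~\ref{S-csq} derives the lower bound, and shows
that no recursively enumerable theory with realizable theorems proves all
instances of the realizable formulae. Section~\ref{S-last} lists some
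questions that remain.

Several ingredients are borrowed. The closest earlier result is the
undecidability of Medvedev's logic of finite problems, which Almeida and
Knudstorp \cite{AK} obtained from a tiling problem; the idea of coding
tilings in a logic of problems is due to that work. It does not settle our
questions, since Medvedev's logic and the logic of realizability are
incomparable (see \cite{Pl2}). Running several computations in parallel,
one of which must converge, goes back to the examples of Rose and Tseitin.
Lemma~\ref{L-test} adapts the argument behind the continuity theorem of
Kreisel, Lacombe and Shoenfield \cite{KLS} and of Tseitin.

\section{Basic facts about realizability} \label{S-basic}

\subsection{Definitions and notations}

We reason classically. We write $e\cdot n$ for the value of the $e$-th
partial recursive function at $n$, $W_e$ for its domain, and $\pair{m,n}$
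for a recursive pairing. By $\hat n$ we denote an index, computed from $n$,
of the constant function with value $n$. The set
$\Tot=\{e\mid W_e=\N\}$ is $\Pi^0_2$-complete.

Formulae are built from variables $P_0,P_1,\dots$ with
$\bot,\land,\lor,\to$, where $\to$ binds most weakly. We put
$\lnot X:=X\to\bot$ and $\top:=\lnot\bot$. A \emph{valuation} $v$ assigns a
subset of $\N$ to each variable. The set $\sem X=\sem X_v$ of
\emph{realizers} of $X$ is given by $\sem{P_i}=v(P_i)$,
$\sem\bot=\emptyset$ and
\begin{align*}
\sem{X\land Y}&=\{\pair{m,n}\mid m\in\sem X,\ n\in\sem Y\},\\
\sem{X_0\lor X_1}&=\{\pair{\delta,n}\mid \delta\in\{0,1\},\ n\in\sem{X_\delta}\},\\
\sem{X\to Y}&=\{e\mid e\cdot n\text{ is defined and in }\sem Y
   \text{ for all }n\in\sem X\}.
\end{align*}
We call $\delta$ the \emph{tag} of $\pair{\delta,n}$. After a recursive
recoding that does not depend on $v$, the realizers of a longer conjunction
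are tuples, and those of $\bigvee_{t\in T}X_t$ are the pairs $\pair{t,n}$
with $n\in\sem{X_t}$.

We say that $X$ \emph{holds} if $\sem X\ne\emptyset$, and that it
\emph{fails} otherwise. These notions obey the classical truth tables. Two
observations will be used constantly. If $X$ fails, then every number
realizes $X\to Y$, and in particular $\lnot X$. If $n$ realizes $Y$, then
$\hat n$ realizes $X\to Y$.

Kleene's realizability of arithmetical sentences treats the connectives in
the same way. A realizer of $\exists x\,\theta(x)$ is a pair of a number
$n$ and a realizer of $\theta(n)$, and a realizer of $\forall x\,\theta(x)$
computes a realizer of $\theta(n)$ from $n$. An \emph{instance} of a
propositional formula is obtained by substituting arithmetical formulae for
its variables.

\medskip\noindent\textbf{Definition } A propositional formula $\varphi$ is
\begin{itemize}
\item \emph{absolutely realizable} if one number realizes it under all
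  valuations;
\item \emph{uniformly realizable} if one number realizes all its closed
  instances;
\item \emph{effectively realizable} if an algorithm finds a realizer for
  each closed instance;
\item \emph{irrefutable} if the universal closure of each instance is
  realizable.\footnote{Free variables matter here: every closed instance of
  a classical tautology has a realizer.}
\end{itemize}
The corresponding sets of formulae clearly satisfy
$\Lg{abs}\subseteq\Lg{uni}\subseteq\Lg{eff}\subseteq\Lg{irr}$.

\subsection{Examples}

\begin{itemize}
\item Rose's formula
  $((\lnot\lnot D\to D)\to\lnot\lnot D\lor\lnot D)\to\lnot\lnot D\lor\lnot D$,
  where $D=\lnot p\lor\lnot q$, is realizable but not intuitionistically
  provable.
\item Tseitin's formula says that $\lnot(p_0\land p_1)$ and the two formulae
  $\lnot p_i\to q_0\lor q_1$ together imply
  $\bigvee_{i,j}(\lnot p_i\to q_j)$. To realize it, apply the realizers of
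  the two implications to $0$ in parallel. One of the $p_i$ fails, so one
  computation converges. If the $i$-th converges first to a pair
  $\pair{j,n}$ with $j\le1$, then $\hat n$ realizes $\lnot p_i\to q_j$,
  whether $p_i$ fails or not.
\end{itemize}

\subsection{A single substitution}

All our refutations use the same instance. Say that a number $w$
\emph{codes} the valuation $P_i\mapsto\{n\mid\pair{i,n}\in W_w\}$. For
$y\in\N$, let $v^y$ be the valuation coded by the last defined term of the
sequence $y\cdot0,\ y\cdot1,\ y\cdot2,\ y\cdot3$, or by $0$ if no term is
defined. The relation $n\in v^y(P_i)$ is arithmetical, so it is defined in
$\N$ by a formula $\theta(y,i,n)$ without $\lor$ and $\exists$. Let
$\varphi(y)$ be the result of substituting $\exists n\,\theta(y,i,n)$ for
each $P_i$ in $\varphi$, and put $\varphi^\sharp:=\forall y\,\varphi(y)$.

\begin{Fact}[Kleene; see \S3.2 of \cite{Tr}] \label{F-neg}
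Let $\theta(\bar x)$ be an arithmetical formula without $\lor$ and
$\exists$. If $\theta(\bar n)$ is realizable, then it is true. There is a
partial recursive function which maps every $\bar n$ such that
$\theta(\bar n)$ is true to a realizer of $\theta(\bar n)$.
\end{Fact}

\begin{Lemma} \label{L-sharp}
If $\varphi^\sharp$ is realizable, then there is a total recursive function
$y\mapsto e_y$ such that $e_y\in\sem\varphi_{v^y}$ for all $y$.
\end{Lemma}

\PROOF
For every propositional formula $\psi$ there are partial recursive maps,
uniform in $y$, from the realizers of the sentence $\psi(y)$ to
$\sem\psi_{v^y}$ and back. For variables this is Fact~\ref{F-neg}. For
$\land$ and $\lor$ one applies the maps already found to the components,
and for $\to$ one composes with them on both sides. Now compose a realizer
of $\varphi^\sharp$ with the map for $\varphi$.
\END

\section{The construction} \label{S-constr}

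\subsection{Domino systems}

A \emph{domino system} $\TT=(T,T_0,H,V,\mu)$ consists of a finite set $T$
of tiles, a subset $T_0$, relations $H,V\subseteq T^2$ and a map
$\mu:T\to\{0,1\}$. A \emph{tiling} is a map $\tau:\N^2\to T$ such that
$\tau(0,0)\in T_0$ and, for all $i,l$,
$$(\tau(i,l),\tau(i+1,l))\in H,\qquad(\tau(i,l),\tau(i,l+1))\in V.$$
The position $(i,l)$ is \emph{marked} if $\mu(\tau(i,l))=1$. A tiling is
\emph{diagonal} if its marked positions are exactly the $(i,i)$, $i\in\N$.

\begin{Fact}[Wang, B\"uchi; cf.\ \cite{BGG}] \label{F-wang}
From a non-deterministic Turing machine with one tape, infinite to the
right, one can compute $T,T_0,H,V$ whose tilings correspond bijectively to
the infinite runs on the blank tape. The tile $\tau(i,l)$ tells whether the
head is on square $i$ at time $l$, and in which state. A recursive run
gives a recursive tiling.
\end{Fact}

Indeed, label $(i,l)$ with the content of square $i$ at time $l$, with
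flags for $i=0$ and $l=0$, and, if the head is there, with the state and
the next instruction. Correctness of such a labelling is a condition on the
origin and on the $3\times2$ windows. The tiles are the correct windows,
and $H,V$ say that neighbouring windows agree on their overlap.

\begin{Lemma} \label{L-dom}
From $e\in\N$ one can compute a domino system $\TT_e$ such that:
\begin{enumerate}[{\bf(a)}]
\item if $e\in\Tot$, then every tiling is diagonal;
\item if $e\notin\Tot$, then some recursive tiling has only finitely many
  marked positions.
\end{enumerate}
\end{Lemma}

\PROOF
Consider the following machine. In its initial state it writes $1$, moves
right, and chooses whether to stay in this state. If it leaves the state
after writing $n+1$ symbols, it never returns to it, continues
deterministically, and halts if and only if $e\cdot n$ is defined. Apply
Fact~\ref{F-wang}, and put $\mu(t)=1$ for the tiles that show the head in
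the initial state. The run that stays in this state gives a diagonal
tiling. The other infinite runs correspond to the numbers $n\notin W_e$;
they are recursive and give finitely many marked positions.
\END

\subsection{The formula $\Phi_\TT$}

Let $J=\{0,1,2,3\}$ be the set of \emph{sorts}. On $J\cup\{-1\}$ define
$j^+:=j+1$, except that $3^+:=1$. The sort $\sigma(i)$ of an integer
$i\ge-1$ is given by $\sigma(-1)=-1$ and $\sigma(i+1)=\sigma(i)^+$. Thus
the natural numbers have the sorts $0,1,2,3,1,2,3,\dots$ Note that $j$,
$j^+$ and $j^{++}$ are always distinct.

Fix a domino system $\TT$ and an extra symbol $*$. For $j\in J\cup\{*\}$
and $k\in J$, let $T_{jk}$ be $T_0$ if $j=k=0$, be $\{0,1\}$ if $j=*$, and
be $T$ otherwise. A \emph{block} consists of the following variables:
\begin{itemize}
\item the \emph{colours} $a_j$ and $b_j$ for $j\in J$;
\item $p_j$ for $j\in J\cup\{*\}$, and $q_k$ for $k\in J$;
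\item $x_{jkt}$ for $j\in J\cup\{*\}$, $k\in J$ and $t\in T_{jk}$.
\end{itemize}
We write $A:=\bigvee_j a_j$, $B:=\bigvee_j b_j$ and
$p_{-1}:=q_{-1}:=\top$. The \emph{conflicts} are the pairs of variables of
the following three types, where $j,k\in J$:
\begin{gather*}
(x_{jkt},\,x_{j^+kt'})\text{ with }(t,t')\notin H,\qquad
(x_{jkt},\,x_{jk^+t'})\text{ with }(t,t')\notin V,\\
(x_{1kt},\,x_{*kt'})\text{ with }t'\ne\mu(t).
\end{gather*}
Let $u$ and $s$ be two more variables. The \emph{clauses} of the block are
\begin{align}
(\lnot a_{j^{++}}\to p_j)\land(p_{j^+}\to\lnot a_{j^+}\lor\lnot a_{j^{++}})
  &\;\to\;\lnot a_{j^+}\lor(a_{j^{++}}\to s) \tag{$\mathrm S^a_j$}\\
(\lnot b_{j^{++}}\to q_j)\land(q_{j^+}\to\lnot b_{j^+}\lor\lnot b_{j^{++}})
  &\;\to\;\lnot b_{j^+}\lor(b_{j^{++}}\to s) \tag{$\mathrm S^b_j$}\\
(\lnot B\to p_j)\land(\lnot A\to q_k)
  &\;\to\;\textstyle\bigvee_{t\in T_{jk}}x_{jkt} \tag{$\mathrm L_{jk}$}\\
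x\land x' &\;\to\;\lnot A\lor\lnot B \tag{$\mathrm K_{xx'}$}\\
(p_*\to\lnot a_1\lor\lnot u) &\;\to\;\lnot a_1\lor\lnot u \tag{$\mathrm C$}\\
(\lnot\lnot(u\lor A)\to p_*) &\;\to\;p_*\lor\lnot u \tag{$\mathrm R$}
\end{align}
with $j\in J\cup\{-1\}$ in the first two lines, $j\in J\cup\{*\}$ and
$k\in J$ in the third, and $(x,x')$ a conflict in the fourth.

Now take three disjoint blocks, with the same $u$ and $s$, and let $\Col$
be the set of their $24$ colours. Let $\Gamma$ be the conjunction of the
clauses of the three blocks and of the clauses $\lnot(c\land c')$ for all
distinct $c,c'\in\Col\cup\{u\}$. We define
$$\Delta:=\bigvee_{c\in\Col}(c\to s),\qquad\qquad
  \Phi_\TT\ :=\ \Gamma\to\lnot u\lor(\lnot u\to\Delta).$$

\begin{Theorem} \label{T-main}
Let $\TT$ be a domino system.
\begin{enumerate}[{\bf(a)}]
\item If every tiling is diagonal, then $\Phi_\TT$ is absolutely
  realizable.
\item If some recursive tiling has only finitely many marked positions,
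  then $\Phi_\TT^\sharp$ is not realizable.
\end{enumerate}
\end{Theorem}

The two parts are proved in the next two sections.

\begin{Rem}
The following picture, in the conventions of \cite{DJ}, explains the
clauses. There are two sequences of minimal points, coloured
$a_{\sigma(i)}$ and $b_{\sigma(l)}$. The variables $p_j$ and $q_k$ describe
points that lie over two consecutive members of a sequence. The formula
$p_j\to\lnot a_j\lor\lnot a_{j^+}$ says that such points are omitted, as
Bellissima's formula $\psi'_w$ does for a single point $w$
\cite[Theorem~3.3]{DJ}. The clauses (S) provide the next point of a
sequence. The clauses (L) read a label off the common successor of two
points, much as the valuations are read off in \cite[Theorem~6.1]{DJ}, and
the clauses (K) make the labels a tiling. Finally, (C) and (R) divide the
first coordinates of sort $1$ into finitely many classes, on which the
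marks must be constant.
\end{Rem}

\section{Realizing the formula} \label{S-real}

\subsection{Finite tests}

\begin{Lemma} \label{L-test}
There is a partial recursive function $\test(g,h)$ with the following
properties. Its values are triples $(\delta,d,F)$, where
$\delta\in\{0,1\}$, $d\in\N$, and $F$ is a finite set, given as a list,
with $h\cdot m=\delta$ for all $m\in F$. Suppose that, under some
valuation, $c_0\land c_1$ fails and $g$ realizes
$$(X\to\lnot c_0\lor\lnot c_1)\;\to\;(c_0\to Y_0)\lor(c_1\to Y_1).$$
\begin{enumerate}[{\bf(a)}]
\item If for every $m\in\sem X$ the value $h\cdot m$ is defined and in
  $\{0,1\}$, and $c_{h\cdot m}$ fails, then $\test(g,h)$ is defined.
\item If $\test(g,h)=(\delta,d,F)$, then $d$ realizes
  $c_\delta\to Y_\delta$, or else $c_\delta$ holds and $F$ meets $\sem X$.
\end{enumerate}
\end{Lemma}

Note that (b) makes no assumption on $h$.

\medskip\PROOF
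The recursion theorem gives, effectively in $g$ and $h$, an index $f$ that
works as follows on input $m$. For $t=m,m+1,\dots$ in turn:
\begin{itemize}
\item if $g\cdot f$ converges within $t$ steps to a pair $\pair{\delta,d}$
  with $\delta\le1$, return $\pair{1-\delta,0}$;
\item otherwise, if $h\cdot m$ converges within $t$ steps to $0$ or $1$,
  return $\pair{h\cdot m,0}$.
\end{itemize}
If $g\cdot f$ converges in exactly $t_0$ steps to $\pair{\delta,d}$ with
$\delta\le1$, put $\test(g,h):=(\delta,d,F)$, where $F$ is the set of
$m<t_0$ such that $h\cdot m$ converges to $\delta$ in fewer than $t_0$
steps. In this case $f\cdot m=\pair{1-\delta,0}$ for all $m\notin F$. In
all other cases $\test(g,h)$ is undefined.

(a) If $\test(g,h)$ is undefined, then $f\cdot m=\pair{h\cdot m,0}$ for all
$m\in\sem X$. So $f$ realizes $X\to\lnot c_0\lor\lnot c_1$. But then
$g\cdot f$ is a pair with tag $0$ or $1$, a contradiction.

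(b) If $c_\delta$ fails, then $d$ realizes $c_\delta\to Y_\delta$. Suppose
that $c_\delta$ holds and that $F$ does not meet $\sem X$. Then
$c_{1-\delta}$ fails and $f$ has the value $\pair{1-\delta,0}$ on $\sem X$.
So $f$ realizes $X\to\lnot c_0\lor\lnot c_1$, and
$g\cdot f=\pair{\delta,d}$ realizes the conclusion.
\END

\subsection{A finite cover}

From now on $g=(g_\gamma)_\gamma$ is a tuple of numbers indexed by the
clauses of $\Gamma$. Until Section~\ref{S-realizer} we work in one block.

\begin{Lemma} \label{L-cover}
There is a partial recursive procedure whose result on $g$, if any, is
either the word ``no'' or a finite set $R$, and which satisfies the
following for every valuation $v$ under which $g$ realizes $\Gamma$.
\begin{enumerate}[{\bf(a)}]
\item If $a_1$ fails, then the procedure terminates.
\item If the result is ``no'', then $u$ fails.
\item If the result is $R$ and $a_1$ holds, then $R$ meets $v(p_*)$.
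\item If the result is $R$ and both $u$ and $A$ fail, then
  $R\subseteq v(p_*)$.
\end{enumerate}
\end{Lemma}

\PROOF
Whenever $g_{\mathrm R}\cdot\hat m$ is a pair $\pair{\delta,r}$, put
$h\cdot m:=\delta$ and $\rho(m):=r$. Compute
$\test(g_{\mathrm C},h)=(\delta,d,F)$. The result is ``no'' if $\delta=1$,
and $R:=\rho(F)$ if $\delta=0$. We apply Lemma~\ref{L-test} with $X=p_*$,
$c_0=a_1$, $c_1=u$ and $Y_0=Y_1=\bot$.

If $m\in v(p_*)$, then $\hat m$ realizes the premise of (R). Hence
\begin{equation} \label{e-rep}
\text{either }\ h\cdot m=0\text{ and }\rho(m)\in v(p_*),\qquad
\text{or }\ h\cdot m=1\text{ and $u$ fails.}
\end{equation}
Together with Lemma~\ref{L-test}\,(a) this gives (a). If $\delta=1$ and $u$
holds, then $F$ contains some $m\in v(p_*)$ by Lemma~\ref{L-test}\,(b). As
$h\cdot m=1$, this contradicts (\ref{e-rep}), which proves (b). If
$\delta=0$ and $a_1$ holds, then $F$ again contains some $m\in v(p_*)$, and
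$\rho(m)\in v(p_*)$ by (\ref{e-rep}). This is (c). Finally, if $u$ and $A$
fail, then every number realizes the premise of (R). So (\ref{e-rep}) is
true for all $m$, and (d) follows.
\END

\subsection{A profinite space of valuations}

Given $g$ and a finite set $R$, we collect information about the unknown
valuation in a theory $\Theta(g,R)$ of \emph{classical} propositional
logic. Its letters are the colours $c$ of the block and the symbols
$[n:X]$, where $n\in\N$ and $X$ is one of $p_j$, $q_k$, $c\to s$. We read
$[n:p_{-1}]$ and $[n:q_{-1}]$ as $\top$. A valuation makes the letter $c$
true if $c$ holds, and makes $[n:X]$ true if $n\in\sem X$.

Let $g_{j,n}$ be an index, computed from $g,j,n$, of the function
$f\mapsto g_{\mathrm S^a_j}\cdot\pair{\hat n,f}$, and let
$$\cell_{jk}(n,m):=g_{\mathrm L_{jk}}\cdot\pair{\hat n,\hat m}.$$

\noindent\textbf{Definition } The axioms of $\Theta(g,R)$ are the following.
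\begin{enumerate}[($\Theta$1)]
\item $\lnot c\to[0:c\to s]$ for each colour $c$ of the block.
\item $a_1\to\bigvee_{r\in R}[r:p_*]$.
\item For all $j\in J\cup\{-1\}$ and $n,h\in\N$ such that
  $\test(g_{j,n},h)=(\delta,d,F)$ is defined,
  \begin{align*}
  &a_{j^+}\land[n:p_j]\;\to\;\textstyle\bigvee_{m\in F}[m:p_{j^+}]
     &&\text{if }\delta=0,\\
  &[d:a_{j^{++}}\to s]\ \lor\ \textstyle\bigvee_{m\in F}
     \big(a_{j^{++}}\land[m:p_{j^+}]\big) &&\text{if }\delta=1.
  \end{align*}
  We also take the analogous axioms for $b$, $q$ and $(\mathrm S^b_j)$.
\item Whenever $\cell_{jk}(n,m)=\pair{t,d}$ and
  $\cell_{j'k'}(n',m')=\pair{t',d'}$, the pair
  $(x,x')=(x_{jkt},x_{j'k't'})$ is a conflict, and
  $g_{\mathrm K_{xx'}}\cdot\pair{d,d'}$ is defined and has tag $\delta$,
  \begin{align*}
  &\lnot\big(A\land[n:p_j]\land[n':p_{j'}]\big) &&\text{if }\delta=0,\\
  &\lnot\big(B\land[m:q_k]\land[m':q_{k'}]\big) &&\text{if }\delta=1.
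  \end{align*}
\end{enumerate}

The consequences of $\Theta(g,R)$ are recursively enumerable, uniformly in
$g$ and $R$. Its models form a profinite space, and the next lemma says
that the relevant valuations define points of this space.

\begin{Lemma} \label{L-sound}
Let $R$ be the result of the procedure of Lemma~\ref{L-cover} on $g$. Then
every valuation under which $g$ realizes $\Gamma$ satisfies $\Theta(g,R)$.
\end{Lemma}

\PROOF
($\Theta$1) is clear, and ($\Theta$2) is Lemma~\ref{L-cover}\,(c).

For ($\Theta$3), note that $\hat n$ realizes $\lnot a_{j^{++}}\to p_j$ if
$n\in\sem{p_j}$, and also if $a_{j^{++}}$ holds. In both cases
Lemma~\ref{L-test} applies to $g_{j,n}$, with
\begin{equation} \label{e-inst}
X=p_{j^+},\quad c_0=a_{j^+},\quad c_1=a_{j^{++}},\quad Y_0=\bot,\quad Y_1=s.
\end{equation}
The axiom for $\delta=0$ is trivially true unless $n\in\sem{p_j}$, and the
axiom for $\delta=1$ is trivially true unless $a_{j^{++}}$ holds. So both
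follow from Lemma~\ref{L-test}\,(b).

For ($\Theta$4), suppose that $A$ holds, $n\in\sem{p_j}$ and
$n'\in\sem{p_{j'}}$. Since $\lnot A$ fails, $\pair{\hat n,\hat m}$ realizes
the premise of $(\mathrm L_{jk})$ whatever $m$ is. So $d$ realizes $x$, and
in the same way $d'$ realizes $x'$. Hence
$g_{\mathrm K_{xx'}}\cdot\pair{d,d'}$ realizes $\lnot A\lor\lnot B$, and
its tag cannot be $0$. The other case is symmetric.
\END

\subsection{Reconstructing the grid}

\begin{Prop} \label{P-grid}
Assume that every tiling is diagonal. Let $v$ be a valuation under which
$g$ realizes $\Gamma$ and all colours of the block fail, and let $R$ be a
finite subset of $v(p_*)$. Then $\Theta(g,R)\vdash[d:c\to s]$ for some
number $d$ and some colour $c$ of the block.
\end{Prop}

In the proof, $v$ only guarantees that computations converge. The colours
are true at other points of the space of models, which need not come from
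valuations.

\medskip\PROOF
Suppose not. Write $\Theta$ for $\Theta(g,R)$, and call a formula
\emph{consistent} if $\Theta$ does not prove its negation. By ($\Theta$1),
every colour of the block is consistent.

\medskip\noindent\textbf{Claim:}
There are numbers $n_i\in\sem{p_{\sigma(i)}}_v$ for $i\ge-1$ such that,
with $[n_i]$ short for $[n_i:p_{\sigma(i)}]$, all the formulae
$a_{\sigma(i+1)}\land[n_i]\land[n_{i+1}]$ are consistent.

\medskip\noindent Proof of the claim:
We choose the $n_i$ inductively, taking care that
$a_{\sigma(i+1)}\land[n_i]$ is consistent. We can start with $n_{-1}=0$.
Given $n_i$, let $j=\sigma(i)$. Let $h$ be an index of the following
partial function. On input $m$, search simultaneously for proofs from
$\Theta$ of
$$\lnot\big(a_{j^+}\land[n_i]\land[m:p_{j^+}]\big)
  \qquad\text{and of}\qquad
  \lnot\big(a_{j^{++}}\land[m:p_{j^+}]\big).$$
Return $0$ if the first proof found is one of the left formula, and $1$ if
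it is one of the right formula. Any $m\in v(p_{j^+})$ at which $h$ is
undefined can serve as $n_{i+1}$.

Suppose that there is no such $m$. As $n_i\in\sem{p_j}_v$,
Lemma~\ref{L-test} applies to $g_{j,n_i}$ with the data (\ref{e-inst}).
Both colours fail under $v$, so $\test(g_{j,n_i},h)=(\delta,d,F)$ is
defined by part (a). Recall that $h$ has the value $\delta$ on $F$. If
$\delta=0$, then ($\Theta$3) gives $\Theta\vdash\lnot(a_{j^+}\land[n_i])$,
against the choice of $n_i$. If $\delta=1$, it gives
$\Theta\vdash[d:a_{j^{++}}\to s]$, against our assumption. This proves the
claim.

\medskip
Symmetrically, there are $m_l\in\sem{q_{\sigma(l)}}_v$ such that all the
formulae $b_{\sigma(l+1)}\land[m_l]\land[m_{l+1}]$ are consistent. For
$i,l\ge0$, the value $\cell_{\sigma(i)\sigma(l)}(n_i,m_l)$ is defined and
realizes the conclusion of $(\mathrm L_{\sigma(i)\sigma(l)})$ under $v$.
Let $\tau(i,l)$ be its tag.

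We check that $\tau$ is a tiling. Clearly $\tau(0,0)\in T_0$. Suppose that
$(\tau(i,l),\tau(i+1,l))\notin H$. Then the two cells provide realizers
under $v$ of the two variables of a conflict. So the last computation in
($\Theta$4) converges with tag $0$ or $1$, and $\Theta$ proves
$\lnot(A\land[n_i]\land[n_{i+1}])$ or $\lnot(B\land[m_l])$. Both are
impossible by the choice of the two sequences. The argument for $V$ is
symmetric.

Now let $\sigma(i)=1$. The formula $a_1\land[n_i]$ is consistent, by the
claim for $i-1$. By ($\Theta$2) there is $r_i\in R$ such that
$a_1\land[n_i]\land[r_i:p_*]$ is consistent. Since $r_i\in v(p_*)$, the
value $\cell_{*\sigma(l)}(r_i,m_l)$ is defined for every $l\ge0$ and
realizes the conclusion of $(\mathrm L_{*\sigma(l)})$. Its tag must be
$\mu(\tau(i,l))$. For otherwise we have a conflict of the third type, and
as before $\Theta$ proves $\lnot(A\land[n_i]\land[r_i:p_*])$ or
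$\lnot(B\land[m_l])$.

Thus $\mu(\tau(i,l))$ depends only on $r_i$ and $l$. As $R$ is finite,
there are $i\ne i'$ of sort $1$ with $r_i=r_{i'}$. Then
$\mu(\tau(i,i))=\mu(\tau(i',i))$, so the tiling $\tau$ is not diagonal.
\END

\subsection{The realizer} \label{S-realizer}

\PROOF[ of Theorem~\ref{T-main}\,(a)]
On input $g$, run the procedures of Lemma~\ref{L-cover} for the three
blocks in parallel, until one of the following happens.
\begin{itemize}
\item One procedure says ``no''. Then return $\pair{0,0}$.
\item Two procedures have produced finite sets. Then return $\pair{1,k}$,
  where $k$ is an index of the following program. It ignores its input and
  enumerates the consequences of the two corresponding theories
  $\Theta(g,R)$. As soon as one of the form $[d:c\to s]$ appears, it
  returns $\pair{c,d}$.
\end{itemize}
This algorithm does not refer to a valuation. Let $v$ be any valuation
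under which $g$ realizes $\Gamma$. At most one colour holds, so at least
two of the procedures terminate, and the algorithm returns a value. In the
first case the value is correct by Lemma~\ref{L-cover}\,(b).

In the second case we must show that $k$ realizes $\lnot u\to\Delta$, so we
may assume that $u$ fails. In one of the two blocks concerned, all colours
fail. For this block, $R\subseteq v(p_*)$ by Lemma~\ref{L-cover}\,(d), so
the program $k$ terminates by Proposition~\ref{P-grid}. Its result realizes
$\Delta$ by Lemma~\ref{L-sound}, whichever block it comes from.
\END

\section{Refuting the formula} \label{S-refute}

Throughout this section, $\tau$ is a recursive tiling with finitely many
marked positions. Choose $N$ of sort $1$ such that no position $(i,l)$ with
$i\ge N$ is marked.

\subsection{The valuations}

For $j\in J$ put
$$D_j:=\{n\in\N\mid\sigma(n)=j\},\qquad \supp_j(n):=\{n,n+1\},\qquad
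  \tau_j:=\tau.$$
For the extra symbol put
$$D_*:=\{n\in D_1\mid n\le N\},\quad
  \supp_*(n):=\{i\in D_1\mid\min(i,N)=n\},\quad \tau_*:=\mu\circ\tau.$$

\begin{Lemma} \label{L-supp}
Let $(x_{jkt},x_{j'k't'})$ be a conflict. Let $(n,m)\in D_j\times D_k$ and
$(n',m')\in D_{j'}\times D_{k'}$ satisfy $\tau_j(n,m)=t$ and
$\tau_{j'}(n',m')=t'$. Then $\supp_j(n)\cap\supp_{j'}(n')$ or
$\supp_k(m)\cap\supp_{k'}(m')$ is empty.
\end{Lemma}

\PROOF
Suppose that both intersections are non-empty. Since $j,j^+,j^{++}$ are
distinct, we get $n'=n$ if $j'=j$, and $n'=n+1$ if $j'=j^+$. The same
applies to $m'$. If $j=1$ and $j'=*$, then $n'=\min(n,N)$. So according to
the type of the conflict, $(n',m')$ is $(n+1,m)$, $(n,m+1)$ or
$(\min(n,N),m)$. The first two cases are impossible because $\tau$ is a
tiling, and the third by the choice of $N$.
\END

\noindent\textbf{Definition }
The \emph{points} are two symbols $\circ$ and $\bullet$, and the pairs
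$(c,i)$ where $i\in\N$ and $c\in\Col$ has subscript $\sigma(i)$. The
\emph{kinds} of these points are $\circ$, $\bullet$ and $c$ respectively.
Each point $z$ determines a valuation $v_z$:
\begin{itemize}
\item $v_z(u)=\{0\}$ if $z=\circ$.
\item If $z=(c,i)$, then $v_z(c)=\{0\}$ and
  $v_z(s)=D_{\sigma(i)}\setminus\{i\}$.
\item In each block, $v_z(p_j)=\{n\in D_j\mid i\in\supp_j(n)\}$ if
  $z=(a_{\sigma(i)},i)$ with a colour of that block, and $v_z(p_j)=D_j$
  otherwise. The sets $v_z(q_k)$ are defined in the same way, with $b$ in
  place of $a$.
\item In each block, $v_z(x_{jkt})=
  \{\pair{n,m}\mid n\in v_z(p_j),\ m\in v_z(q_k),\ \tau_j(n,m)=t\}$.
\end{itemize}
All values not specified are empty. A code of $v_z$ can be computed from
$z$.

A partial function $\pi$ is \emph{safe at $z$} for a clause $X\to Y$ if,
under $v_z$, all the values it takes on $\sem X$ lie in $\sem Y$. It is
\emph{total at $z$} if it is defined on all of $\sem X$.

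\begin{Lemma} \label{L-safe}
For every clause of $\Gamma$ there are partial recursive functions
$\pi^\circ$, $\pi^\bullet$ and $\pi^c$ for $c\in\Col$ such that:
\begin{enumerate}[{\bf(a)}]
\item $\pi^\circ$ is total at $\circ$ and safe at all points;
\item $\pi^\bullet$ is total at $\bullet$ and safe at all points except
  possibly $\circ$;
\item $\pi^c$ is total and safe at all points of kind $c$.
\end{enumerate}
\end{Lemma}

\PROOF
For the clauses $\lnot(c\land c')$ any function will do. In the other
cases, ``read $n\in D$ from $f$'' means: compute $n=f\cdot0$, and diverge
unless $n\in D$. When checking safety at $z$, we assume that the input
realizes the premise under $v_z$.

\smallskip
\emph{Clauses} (K). On input $\pair{\pair{n,m},\pair{n',m'}}$, return
$\pair{0,0}$ if the supports of $n$ and $n'$ are disjoint, and $\pair{1,0}$
otherwise. This is decidable, as the support of $n$ has two elements. If
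$A$ holds at $z=(c,i)$, then $i$ lies in both supports, so $\pair{0,0}$ is
not returned. If $B$ holds, then the supports of $m$ and $m'$ meet, so
$\pair{1,0}$ is not returned by Lemma~\ref{L-supp}. This function is total
and safe everywhere, and serves for all kinds.

\smallskip
\emph{Clauses} $(\mathrm L_{jk})$. On input $\pair{f,f'}$, the function
$\pi^\circ=\pi^\bullet$ reads $n\in D_j$ from $f$ and $m\in D_k$ from $f'$,
and returns $\pair{\tau_j(n,m),\pair{n,m}}$. If $B$ fails at $z$, then
$n\in v_z(p_j)$ because $f$ realizes $\lnot B\to p_j$. If $B$ holds, then
$n\in D_j=v_z(p_j)$. In the same way $m\in v_z(q_k)$, so the function is
safe everywhere. It is total wherever $A$ and $B$ fail, so it also serves
as $\pi^c$ for the colours of the other blocks. If $c$ is one of the $a$'s
of this block, then $\pi^c$ reads only $n$ and uses $m=\min D_k$; this
works because $v_z(q_k)=D_k$ at points of kind $c$. The case of the $b$'s
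is symmetric.

\smallskip
\emph{Clauses} $(\mathrm S^a_j)$, and symmetrically $(\mathrm S^b_j)$. Let
$\pi^c$ be constant, with value $\pair{1,0}$ if $c=a_{j^+}$ and
$\pair{0,0}$ otherwise. On input $\pair{f,f'}$, the function
$\pi^\circ=\pi^\bullet$ reads $n\in D_j$ from $f$; if $j=-1$, it puts
$n=-1$ instead. It then computes the tag of $f'\cdot(n+1)$. It returns
$\pair{0,0}$ if the tag is $0$, and $\pair{1,\widehat{n+2}}$ if the tag is
$1$. It is total at $\circ$ and $\bullet$, because there $v_z(p_{j^+})$ is
all of $D_{j^+}$.

Suppose that the tag is $0$ and that $a_{j^+}$ holds at $z$, say
$z=(a_{j^+},i)$. Then $i=n+1$. For $j=-1$ this is clear; otherwise
$n\in v_z(p_j)$, so $i\in\{n,n+1\}$, and $\sigma(i)\ne\sigma(n)$. Hence
$n+1\in v_z(p_{j^+})$, and the tag $0$ shows that $a_{j^+}$ fails, a
contradiction. So the value $\pair{0,0}$ is always correct.

Suppose that the tag is $1$. The value is correct if $a_{j^{++}}$ fails, so
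let $z=(a_{j^{++}},i)$. If $i=n+2$, then $n+1\in v_z(p_{j^+})$, and the tag
$1$ shows that $a_{j^{++}}$ fails, a contradiction. Hence $i\ne n+2$, and
$n+2\in v_z(s)$ as required.

\smallskip
\emph{Clauses} (C) \emph{and} (R). Since $u$ holds only at $\circ$, the
constant $\pair{1,0}$ serves as $\pi^\bullet$ and as every $\pi^c$.

For (C), the function $\pi^\circ$ applies its input $f$ to the finitely
many $n\in D_*$. When all computations have converged, it returns
$\pair{0,0}$ if all results have tag $0$, and $\pair{1,0}$ otherwise. At
$\circ$ we have $v_z(p_*)=D_*$ and $u$ holds, so all computations converge
with tag $0$. If $z=(a_1,i)$, then $\min(i,N)\in v_z(p_*)$, so some tag is
$1$. At all other points both values are correct.

For (R), the function $\pi^\circ$ reads $n\in D_*$ from its input and
returns $\pair{0,n}$. If $u\lor A$ holds at $z$, in particular if
$z=\circ$, then this converges and $n\in v_z(p_*)$. Otherwise
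$v_z(p_*)=D_*$, so any value returned is correct.
\END

\subsection{The diagonal argument}

\PROOF[ of Theorem~\ref{T-main}\,(b)]
Suppose that $\Phi_\TT^\sharp$ is realizable, and let $y\mapsto e_y$ be as
in Lemma~\ref{L-sharp}. For a number $y$ and a tuple $g=(g_\gamma)_\gamma$,
consider the following semi-decidable events.
\begin{enumerate}[(E1)]
\item $e_y\cdot g$ converges to a pair $\pair{1,k}$.
\item In addition, $k\cdot0$ converges to a pair $\pair{c,h}$ with
  $c\in\Col$.
\item In addition, $h\cdot0$ converges to a number $i$ such that $(c,i)$ is
  a point.
\end{enumerate}
By the recursion theorem for finitely many simultaneous indices, we can
choose $y$ and the $g_\gamma$ so that they behave as follows.
\begin{itemize}
\item $y\cdot0$ is a code of $v_\circ$. If (E1) occurs, $y\cdot1$ is a code
  of $v_\bullet$. If (E2) occurs, $y\cdot2$ is a code of $v_{(c,i_0)}$,
  where $i_0$ is least such that $(c,i_0)$ is a point. If (E3) occurs,
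  $y\cdot3$ is a code of $v_{(c,i)}$. Each of the last three values is
  undefined if its event does not occur.
\item On input $n$, the program $g_\gamma$ computes $\pi^\circ(n)$ for the
  clause $\gamma$, and waits for the events in parallel. When it sees (E1)
  it also starts $\pi^\bullet(n)$, and when it sees (E2) it also starts
  $\pi^c(n)$. It returns the first value obtained.
\end{itemize}
Then $v^y=v_z$ for a point $z$. This point is $\circ$ if (E1) does not
occur, it is $\bullet$ if (E1) occurs but (E2) does not, and it has kind
$c$ otherwise. In each case, Lemma~\ref{L-safe} shows that all functions
that $g_\gamma$ can start are safe at $z$, and that one of them is total at
$z$. Hence $g$ realizes $\Gamma$ under $v_z$, and $e_y\cdot g$ realizes
$\lnot u\lor(\lnot u\to\Delta)$.

If (E1) did not occur, then $z=\circ$ and $u$ would hold, which forces the
tag $1$. So (E1) occurs, $u$ fails, and $k\cdot0$ realizes $\Delta$. So
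(E2) occurs, $z$ has kind $c$, and $h$ realizes $c\to s$. As $0\in v_z(c)$,
the number $i=h\cdot0$ is defined and lies in $v_z(s)$. So (E3) occurs and
$z=(c,i)$. But $i\notin v_{(c,i)}(s)$ by definition.
\END

\section{Some consequences} \label{S-csq}

Write $\Phi_e$ for the formula associated with the system $\TT_e$ of
Lemma~\ref{L-dom}. It can be computed from $e$.

\begin{Theorem} \label{T-hard}
Every set $\mathbf L$ of formulae with
$\Lg{abs}\subseteq\mathbf L\subseteq\Lg{irr}$ is $\Pi^0_2$-hard under
many-one reductions.
\end{Theorem}

\PROOF
By Lemma~\ref{L-dom} and Theorem~\ref{T-main}, we have $\Phi_e\in\Lg{abs}$
if $e\in\Tot$, and $\Phi_e\notin\Lg{irr}$ otherwise.
\END

\begin{Cor}
Each of the logics $\Lg{abs}$, $\Lg{uni}$, $\Lg{eff}$ and $\Lg{irr}$ is
undecidable and not recursively axiomatisable. None of them is the logic of
a recursively enumerable class of finite Heyting algebras.
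\end{Cor}

\PROOF
A recursively axiomatisable logic is $\Sigma^0_1$, and the logic of a
recursively enumerable class of finite algebras is $\Pi^0_1$. A
$\Pi^0_2$-hard set is neither.
\END

In particular, Varpakhovski\u{\i}'s calculus does not derive all realizable
formulae. Moreover, $\Lg{abs}$ is the set of formulae valid in all
subobject lattices of the effective topos \cite{Hy}. So the propositional
logic of this topos is not recursively axiomatisable either.

\begin{Cor}
Let $S$ be a recursively axiomatised arithmetical theory all of whose
closed theorems are realizable. Then some absolutely realizable
propositional formula has an instance that is not provable in $S$.
\end{Cor}

This applies to Heyting arithmetic with Markov's principle and the extended
Church's thesis (see \S3.2 of \cite{Tr}).

\medskip\PROOF
The set $\{e\mid S\vdash\Phi_e^\sharp\}$ is recursively enumerable, and it
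is contained in $\Tot$ by Theorem~\ref{T-main}\,(b). So it misses some
$e\in\Tot$, and $\Phi_e$ is as required.
\END

\section{Further remarks and open problems} \label{S-last}

Theorem~\ref{T-hard} is a lower bound only. From its definition,
$\Lg{abs}$ is a $\Pi^1_1$ set.

\begin{Problem}
What is the exact complexity of the four logics? Are they arithmetical?
\end{Problem}

The four notions of realizability agree on the formulae $\Phi_e$, so our
construction does not separate them.

\begin{Problem}
Is every irrefutable formula absolutely realizable?
\end{Problem}

The number of colours in $\Phi_\TT$ is fixed, but the number of variables
$x_{jkt}$ grows with $\TT$. Bellissima's model in two variables contains an
infinite antichain of definable points \cite{Be}, which might be used in
their place.

\begin{Problem}
Is there an $n$ such that realizability of formulae in $n$ variables is
undecidable? If so, what is the least one?
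\end{Problem}

\end{document}
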